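\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\diag}{\operatorname{diag}}

\title{\normalsize Finding Near-Linear Cliques after Random Planting,\\ with No Assumptions on the Host Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feige asked how large a clique can be found efficiently after a clique is planted on a random vertex set of an arbitrary host graph. We show that if $cn$ of the $n$ vertices are planted, then a clique of size $n^{1-\epsilon}$ can be found in polynomial time, for all fixed $c,\epsilon>0$ and every host. Previous guarantees of this order required the maximum degree of the host to be bounded away from $n$, and it was open whether a degree condition is necessary. Without one, the best known bound was the worst-case $n^{\Omega(c)}$. We analyze the planting as a randomized experiment with unrestricted interference. The analysis controls only an unknown subset of well-behaved units, and the algorithm optimizes over all hypotheses for that subset.
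\end{abstract}

\section{Introduction}

Algorithms for planted cliques usually rely on two sources of randomness: the graph is random, and so is the location of the clique. To learn which of these matters, \citet{feige} proposed a model that keeps only the second. An adversary fixes a host graph on $n$ vertices, a uniformly random set $S$ of $\lfloor cn\rfloor$ vertices is made into a clique, and the algorithm sees only the result. Two questions about this model are the following:
\begin{enumerate}
\item How large a clique can be found in polynomial time? If a graph is only known to contain a clique of size $cn$, the best algorithms return one of size $n^{\Omega(c)}$.
\item Must the host be restricted in order to do better? \citet{abd} obtain large cliques when every vertex of the host has many non-neighbors, and leave open whether a condition on degrees is necessary.
\end{enumerate}
We answer both questions at the level of the exponent. For every host, a clique of size $n^{1-\epsilon}$ can be found in polynomial time (Theorem~\ref{th:main}). We do not obtain size $\Omega(n)$, and whether that is possible for every host remains open.

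Our analysis resembles an idea from causal inference. \citet{choi} bounds the number of units affected by an experiment, under arbitrary interference. He observes that the units who are unaffected form an unknown set that randomization must split evenly between treatment and control. Statistics restricted to this set behave simply, whatever the other units do. Since they cannot be computed, he optimizes over every hypothesis for the set.

Planting is also a randomized experiment, with $S$ as the treated group. Our argument takes the following form: a set that is determined by unaffected information, and that contains no treated vertex, must be small. Applied to all solutions of a semidefinite program at once, this allows correct guesses about $S$ to be extended across single edges. The extension works even though most of our guesses are wrong, in arbitrary ways, and we cannot tell which.

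\section{Related Work}

The closest work is \citet{abd}. If the host has maximum degree $(1-p)n$, their algorithm finds a clique of size $\frac n5(c/3)^{(4/c)\log_2(2/p)}$ in almost linear time. This is $\Omega(n)$ for constant $p$, where it is stronger than our bound. It is vacuous once $p\le n^{-c/(4\log_2(3/c))}$. Their method sorts vertices by degree, and they construct hosts on which degree ordering gives little hope beyond size $\tilde O(\sqrt n)$. For unrestricted hosts, we know of no earlier guarantee beyond the worst-case bounds of \citet{bh} and \citet{ak}.

When the host is $G(n,1/2)$, planted cliques of size $\Omega(\sqrt n)$ can be recovered \citep{aks}. The model of \citet{fk} allows an arbitrary graph outside the clique, but needs randomness in the edges leaving it; see \citet{bks}, \citet{bbks} and \citet{gw}. \citet{df} study colorings planted in expanders, and \citet{fg} study adversarial planting in a random host.

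We borrow several devices. We stop a random walk when it ceases to spread, as in \citet{abs}, and pass to a common neighborhood, as in dependent random choice \citep{fs}. We isolate an independent component by randomly contracting third moments, as in Jennrich's algorithm \citep{harshman}. Union bounds over discretized semidefinite solutions are used for other semirandom problems by \citet{kmm} and \citet{mmv}. Our clusters are subsampled and grown in the manner of \citet{bs}, and treating an independent set with a small neighborhood as progress is due to \citet{blum}.

\section{Methodology (a single step)}\label{sec:basic}

This section shows how knowledge of $S$ can be extended by one edge. Section~\ref{sec:general} builds the full algorithm around this step, Section~\ref{sec:theory} states its guarantees, and Section~\ref{sec:examples} gives examples. Proofs are in the supplement.

\subsection{Preliminaries and Overview}

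We work with complements and look for an independent set. Let $F$ be the complement of the host, on the vertex set $[n]$. The observed graph $G$ is $F$ with all edges inside $S$ deleted. The neighborhoods of untreated vertices are unaffected:
\begin{equation}\label{eq:unaffected}
N_G(v)=N_F(v)\qquad\text{for all }v\notin S.
\end{equation}
Let $s_v=1\{v\in S\}$. Except in Theorem~\ref{th:main}, the $s_v$ are independent Bernoulli$(c)$ variables.

Fix $c\in(0,1)$ and $\epsilon\in(0,1/10)$, and let
\[K=n^{\epsilon},\qquad D=n^{2\epsilon},\qquad \zeta=e^{\sqrt{\log n}}.\]
Constants $C$ depend only on $c$ and $\epsilon$. We write $a\lesssim b$ if $a\le(\log n)^Cb$. Thus $\zeta$ exceeds every factor hidden by $\lesssim$, while $\zeta=n^{o(1)}$. ``With high probability'' (w.h.p.) means with probability $1-o(1)$, uniformly in $F$. We omit the rounding of large integers.

Two kinds of random choices made by the algorithm will be called \emph{public coins}. The first retains each pair of vertices with probability $1/D$, giving subgraphs $F^\circ\subseteq F$ and $G^\circ\subseteq G$. The second is a collection of independent random streams, each indexed by $O(\log n)$ bits, from which samples of vertices are drawn.

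\paragraph{Overview of Approach}
\begin{enumerate}
\item Guess $S$ on many small sets, called blocks. An unknown $1/\mathrm{polylog}(n)$ fraction of the guesses will be exactly right.
\item Extend the guesses to neighboring vertices, using a program that ranges over all hypotheses for the right blocks.
\item Show that the right blocks are extended correctly, because their errors lie in a set that has a short description and avoids $S$.
\item Repeat, so that clusters of consistent guesses grow. When they can no longer grow, combine them into an independent set.
\end{enumerate}

\subsection{Describable Sets}

A \emph{decoding rule} maps bit strings to subsets of $[n]$. It may depend on $F$ and the public coins, but not on $S$. Our proofs use a bounded number of such rules, and the algorithm never evaluates them. A set is \emph{$b$-describable} if it is the image of a string of at most $b$ bits. The string may depend on $S$ in any way.

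Proposition~\ref{pr:balance} states that describable sets contain their share of both treated and untreated vertices.

\begin{proposition}\label{pr:balance}
W.h.p., for every $b$ and every $b$-describable set $A$,
\[\min(|A\cap S|,|A\setminus S|)\ \ge\ \tfrac12\min(c,1-c)\,|A|-b-\log n .\]
\end{proposition}

\subsection{Extending a Guess}\label{sec:extend}

A \emph{block} $z$ is a set $Q_z\subseteq[n]$ together with a guess $I_z\subseteq Q_z$. Given a reference set $H\subseteq[n]$, we call $z$ \emph{true} if $I_z=Q_z\cap S$ and $Q_z$ can be decoded from $H$ and $O(\log n)$ further bits. Let $\Z$ be a collection of polynomially many blocks.

A \emph{query} is a triple $q=(z,v,T)$ with $z\in\Z$, $v\in Q_z\setminus I_z$, $T\subseteq N_G(v)$ and $|T|\ge D$. It asks for an estimate $\hat S_q$ of $T\cap S$. Given $N\geq1$ queries and a precision $\theta\in[1/n,1]$, we begin with every $\hat S_q$ empty. We then solve the following semidefinite program over vectors $y_z,x_w$ of norm at most 1:
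\begin{equation}\label{eq:sdp}
\begin{aligned}
\text{maximize}\quad&\sum_{q=(z,v,T)}\frac1{|T|}\sum_{w\in T\setminus\hat S_q}\langle y_z,x_w\rangle\\
\text{subject to}\quad&\langle y_z,x_w\rangle=0\quad\text{whenever $w$ has a $G$-neighbor in $I_z$.}
\end{aligned}
\end{equation}
If the value is below $\theta^2N/2$, we halt. Otherwise we add to each $\hat S_q$ all $w\in T$ with $\langle y_z,x_w\rangle\ge\theta^2/4$, and solve again.

Proposition~\ref{pr:extend} states that nearly all queries from true blocks are answered accurately. Nothing is assumed about the other blocks.

\begin{proposition}\label{pr:extend}
The procedure halts after at most $4/\theta^2$ updates. On the event of Proposition~\ref{pr:balance}, there is a set $B\subseteq[n]$ with
\[|B|\lesssim |H|+\theta^{-7}\left(|\Z|+n/D\right)\]
such that all but at most $\theta N$ of the queries $q=(z,v,T)$ with $z$ true and $v\notin B$ satisfy $|\hat S_q\,\triangle\,(T\cap S)|\le\theta|T|$.
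\end{proposition}

\paragraph{Discussion}
Program \eqref{eq:sdp} relaxes the choice of a set of blocks and a set of vertices that are compatible with each other. The true blocks together with $S$ form one such choice, so the procedure cannot halt while much of $S$ is missing. Conversely, suppose that a solution pairs true blocks with vertices $w\notin S$. By \eqref{eq:unaffected}, the neighbors of these vertices in the blocks would be a typical mixture of treated and untreated vertices. The constraint allows only untreated ones, so such pairings must be rare.

\section{Generalization to the whole graph}\label{sec:general}

A \emph{system} is a collection of blocks, partitioned into \emph{clusters}. Section~\ref{sec:init} constructs a first system. Sections~\ref{sec:stop} and~\ref{sec:grow} give the two operations that are applied to each system, and Section~\ref{sec:comp} assembles them.

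\subsection{Initial Blocks}\label{sec:init}

Let
\[\alpha=\frac{\epsilon}{20},\quad r=\frac{1+\alpha}2,\quad\gamma=\frac{\alpha^2\epsilon}{100},\quad\delta=n^{-\alpha\epsilon/10},\quad m=\delta^{-1/10},\]
and let $t$ belong to $\mathcal T=\{2\cdot4^j:0\le j\le\lceil\alpha/\gamma\rceil\}$.

\paragraph{A random walk}
Let $\mu(u,v)$ be the law of a uniform vertex $u$ and a uniform $F$-neighbor $v$ of $u$, with $v=u$ if $u$ is isolated. Let $\pi$ be the law of $v$. Consider the walk $x_0,x_1,\ldots$ that starts uniformly and alternates between forward steps, with probabilities $n\mu(u,v)$, and backward steps, with probabilities $\mu(u,v)/\pi(v)$. Its even positions are uniform and its odd positions have law $\pi$.

Let $\nu_j$ be the law of $(x_0,\ldots,x_j)$. Let $p_j$ be the $j$-step transition matrix that ends at an even position. For even $j$, $\nu_j$ is invariant under reversal and $p_j$ is symmetric. Define
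\[f_a(b)=p_t(a,b)^r,\qquad\Gamma(a,a')=\langle f_a,f_{a'}\rangle,\]
\[\lambda(v,b,a,a')=\nu_2(a,v,a')\,f_a(b)f_{a'}(b).\]
We write $|\lambda|$ for the total mass of $\lambda$, and call $o=(v,b)$ the \emph{anchor}. Given the anchor, $a$ and $a'$ are independent with a common law $\rho_o$. These quantities require knowledge of $F$. Their computable versions, with $G$ in place of $F$, carry a superscript $G$.

\paragraph{The effect of planting}
For independent Bernoulli$(c)$ bits $\sigma,\tau,\sigma_0,\sigma_1,\ldots$ and even $j$, let
\[\omega(\sigma,\tau)=\frac{1-\sigma\tau}{1-c\sigma},\qquad h(\tau)=\E_\sigma\,\omega(\sigma,\tau),\]
\[\Omega(\sigma_0,\ldots,\sigma_j)=\prod_{i\text{ odd}}\frac{\omega(\sigma_{i-1},\sigma_i)\,\omega(\sigma_{i+1},\sigma_i)}{h(\sigma_i)}.\]
We will show that planting multiplies the probability of a typical path by about $\Omega$. Let
\[g(\sigma,\tau)=\E[\Omega(\sigma_0,\ldots,\sigma_t)\mid\sigma_0=\sigma,\sigma_t=\tau],\]
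\[\Psi(\sigma,\sigma')=\E_\tau[g(\sigma,\tau)^rg(\sigma',\tau)^r].\]
For $t=2$, $g$ is the Gram matrix of two linearly independent functions. For larger $t$ it is a power of this kernel. So $g$ is nonsingular with positive entries. It follows that $\Psi$ is positive definite with positive entries.

Let $\phi(\sigma)$ be proportional to $\omega(\sigma,0)g(\sigma,\tau_*)^r$, scaled so that $\E\phi(\sigma)=1$, and let $c'=c\,\phi(1)$. The two choices of $\tau_*\in\{0,1\}$ give different values of $c'$, since $g$ is nonsingular. We fix one for which $c'\ne1/2$.

\paragraph{Drawing a block}
\begin{enumerate}
\item Draw an anchor $o$ from $\lambda^G/|\lambda^G|$.
\item From a new public stream, read pairs $(a_j,U_j)$ that are uniform on $[n]\times[0,\max\phi]$. Accept $a_j$ if $U_j\le\rho^G_o(a_j)$, and continue until $m$ vertices are accepted.
\item Let $L$ be the $m\times m$ matrix of the values $\log\Gamma^G$ on the accepted vertices, with zero diagonal. With $\Pi=I-\mathbf 1\mathbf 1^T/m$ and a standard Gaussian vector $w$, let
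\[M=\Pi L\Pi/m,\qquad Y(w)=\sqrt m\,M\diag(Mw)M.\]
For each vector $x$ in an orthonormal eigenbasis of $Y(w)$ whose eigenvalue has modulus at least $1/\log m$, list the bit vectors $1\{Mx>0\}$ and $1\{Mx<0\}$. Draw $\hat s$ uniformly from this list, or arbitrarily if the list is empty.
\item Let $Q$ contain the accepted $a_j$ with $U_j\le\rho^G_o(a_j)\min\phi/\phi(\hat s_j)$. Let $I$ contain those members of $Q$ with $\hat s_j=1$.
\end{enumerate}
The initial system consists of $n^{1-4\alpha}$ independent blocks, each in its own cluster.

\subsection{The Stopping Step}\label{sec:stop}

The algorithm has $J=\lceil2/\epsilon\rceil$ levels. Let $k_0=\frac12m\min\phi$ and $k_{j+1}=k_j^{1/30}$, and let
\[\Lambda=k_J,\qquad R=\lceil\log n/\log\Lambda\rceil,\qquad\kappa_i=K\zeta^{\,i-R-2},\qquad\kappa_*=K/\zeta.\]
Then $\Lambda=n^{\Omega(1)}$, $R=O(1)$, and $\kappa_i=n^{\epsilon-o(1)}$ for $0\le i\le R$. For a system $\Z$ at level $j$, we write $k=k_j$, $k'=k_{j+1}$ and $X=k|\Z|$. Each level also has two caps $L_1$ and $L_2$. These are sufficiently large powers of $\log n$, chosen in that order.

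The stopping step maintains $K$ \emph{groups}, each with its own set of marked vertices, initially empty. It takes the clusters one at a time and assigns each to a uniformly random group. Each block $z$ of the cluster then goes through $I_z$, until it has processed $k$ vertices or has none left. It skips any vertex that was marked in the group when the cluster was assigned, and any vertex that has already been processed $L_1$ times in total. A vertex $v$ is processed as follows:
\begin{enumerate}
\item If $v$ has at least $\kappa_*$ unmarked $G^\circ$-neighbors, mark $\kappa_*$ of them and call $v$ \emph{full}.
\item Otherwise, mark all of its $G^\circ$-neighbors and call $v$ \emph{kept}.
\end{enumerate}
From the kept vertices of each cluster, we delete a maximal matching of $G^\circ$. Each group then returns the union of what remains.

These sets are independent in $G^\circ$. No edge survives within a cluster, and the neighbors of a kept vertex are skipped by all later clusters of its group.

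\subsection{The Growth Step}\label{sec:grow}

The growth step uses the same groups. Group $\ell$ has a set $H_\ell$, initially empty. For each stage $i=1,\ldots,R$, we do the following:
\begin{enumerate}
\item For every block $z$, in group $\ell$ say, and every $v\in Q_z\setminus I_z$, let $T=N_G(v)\setminus H_\ell$. Form the query $(z,v,T)$ if $|T|\ge D$. Answer the queries of all groups together by Section~\ref{sec:extend}, with $\theta=1/(k'\Lambda^2)$.
\item While possible, \emph{select} a query $q=(z,v,T)$ of this stage that has not been selected and that meets three conditions:
\begin{itemize}
\item $z$ has had fewer than $k$ selections in this stage;
\item $v$ has had fewer than $L_2$ selections over all stages;
\item $|T\setminus H_\ell|\ge\max(D,|T|/\Lambda)$, for the current value of $H_\ell$.
\end{itemize}
Each selection immediately creates $\lceil\kappa_i/k'\rceil$ new blocks in the cluster of $z$. For each one, $Q$ consists of $4\Lambda k'$ uniform draws from $T$, read from a new public stream, and $I=Q\cap\hat S_q$. After each new block, we add $k'$ vertices of $Q\setminus H_\ell$ to $H_\ell$, or all of them if there are fewer.
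\end{enumerate}
For each $\ell$ and $i$, the blocks created in group $\ell$ during stage $i$ form a \emph{child system} at level $j+1$.

\subsection{Computation}\label{sec:comp}

For each $t\in\mathcal T$, we draw an initial system. We apply both steps to it and, recursively, to all child systems below level $J$. On each set returned by a stopping step, we run the minimum-degree greedy algorithm for independent sets in $G$. We also run it on the vertices of $G$-degree below $D$, and we output the largest set found.

There are $O((KR)^J)$ systems, each with at most $n^{1+2\epsilon J}$ blocks, so the running time is polynomial. We treat numerical operations as exact, since the comparisons below all have inverse-polynomial slack.

\section{Theory}\label{sec:theory}

If many vertices have low degree, then the greedy algorithm already succeeds. Assumption~\ref{as:deg} describes the remaining case. It is not needed for our main result.

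\begin{assumption}\label{as:deg}
Fewer than $n/K$ vertices have $F$-degree below $D$.
\end{assumption}

We call a system at level $j$ \emph{valid} if $|Q_z|\le4\Lambda k$ for all $z$, and there are a reference set $H$ and a collection of \emph{sound} clusters such that
\begin{enumerate}
\item[V1.] $|H|\lesssim X/\zeta$;
\item[V2.] the sound clusters contain $\gtrsim|\Z|$ true blocks, which we call \emph{good}, and $\lesssim|\Z|/\zeta$ other blocks;
\item[V3.] the sets $Q_z$ of the good blocks have pairwise disjoint subsets of size $k$.
\end{enumerate}
The hidden powers of $\log n$ may depend on $j$. The algorithm does not know which clusters are sound.

Theorem~\ref{th:init} concerns the starting point. It states that the guesses of Section~\ref{sec:init} are right often enough.

\begin{theorem}\label{th:init}
Under Assumption~\ref{as:deg}, there is a $t\in\mathcal T$, depending only on $F$, for which the initial system is valid w.h.p.
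\end{theorem}

Theorem~\ref{th:step} concerns one level of the recursion. It states that a valid system either yields a large set, or has a valid child whose clusters are much larger.

\begin{theorem}\label{th:step}
Consider a valid system at level $j<J$, with $X\ge n^{1-\epsilon}$ and with $\mathcal C$ clusters. Except on an event of probability $o(1)$, at least one of the following holds:
\begin{enumerate}
\item The stopping step returns a set of size $\gtrsim X/K$.
\item Some child system is valid, and its parameters satisfy $X'\ge n^{-o(1)}X$ and $X'/\mathcal C'\ge n^{\epsilon-o(1)}X/\mathcal C$.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:main} is our main result. It is stated in the original terms of cliques and a planted set of fixed size.

\begin{theorem}\label{th:main}
For every $c\in(0,1)$ and $\epsilon>0$, there is a randomized polynomial-time algorithm with the following property. Let a clique be planted on a uniformly random set of $\lfloor cn\rfloor$ vertices of any $n$-vertex graph. Given the result, the algorithm returns a clique of size at least $n^{1-\epsilon}$ with probability $1-o(1)$, uniformly over the graph.
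\end{theorem}

\section{Examples}\label{sec:examples}

The following informal examples indicate the purpose of each part of the algorithm. They are not used in the proofs.

\begin{example}(Uneven degrees)
Let $F$ contain each edge $uv$ with probability $\psi_u\psi_v$, where the weights $\psi_u$ are spread over a polynomial range. Planting lowers a degree by the factor $1-c$, which a smaller weight can imitate. However, any factor that depends on a single vertex contributes an additive row or column effect to $L$, and centering removes it. What remains is the interaction in $\log\Psi$.
\end{example}

\begin{example}(Weak links)
Let $F$ consist of dense pieces of size $\sqrt n$, each containing several large independent sets of its own. Join the pieces by a graph of degree $n^{0.1}$. A short walk rarely leaves its piece, so the initial blocks cannot tell $S$ from the other candidates. An inconsistent choice among the candidates leaves many links uncut. In the growth step, the sets $H_\ell$ absorb the pieces that have been reached, so later queries consist of links. Proposition~\ref{pr:extend} then carries the right choice across them.
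\end{example}

\paragraph{Supplemental Materials} The supplement lists open questions and proves all of the stated results.

\newpage
\begin{center}{\large\bf Supplementary Material}\end{center}
\appendix

\section{Directions for Future Work}

The main remaining question is whether size $\Omega(n)$ is attainable for every host. Our argument needs polynomially large degrees in $F$, and falls back on the greedy algorithm below that range. We also keep $c$ fixed, and our bounds take effect only for extremely large $n$. It would be useful to know whether the method applies to planted bicliques, or to planted sets of size $n^{1-\Omega(1)}$.

\section{Proofs}

\subsection{Proof of Propositions \ref{pr:balance} and \ref{pr:extend}}

\begin{proof}[Proof of Proposition~\ref{pr:balance}]
Condition on the public coins. For a fixed set $A$ we have $\E e^{-|A\cap S|}\le e^{-c|A|/2}$, and so
\[P\big(|A\cap S|\le c|A|/2-b-\log n\big)\le e^{-b}/n.\]
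Summing over the $2^b$ strings of each length $b$ gives $O(1/n)$. The same argument applies to $A\setminus S$.
\end{proof}

We will use the lemma of \citet{jl} in the following form. Any $n^{O(1)}$ vectors of norm at most 1 can be mapped into dimension $O(\eta^{-2}\log n)$ so that all inner products change by at most $\eta$. For $\eta\ge n^{-O(1)}$, each coordinate can then be rounded to $O(\log n)$ bits.

\begin{proof}[Proof of Proposition~\ref{pr:extend}]
Give weight $1/|T|$ to each pair $(q,w)$ with $w\in T$. The total weight is $N$. Pairs with inner product below $\theta^2/4$ contribute at most $\theta^2N/4$ to \eqref{eq:sdp}. Each update therefore adds pairs of weight at least $\theta^2N/4$, and there are at most $4/\theta^2$ updates.

\emph{Missed vertices.} Let $e$ be a unit vector. Set $x_w=s_we$, and set $y_z=e$ for true $z$ and $y_z=0$ otherwise. This is feasible, because $S$ is independent in $G$. Its value is the sum of $|(T\cap S)\setminus\hat S_q|/|T|$ over the queries from true blocks. At termination this sum is below $\theta^2N/2$, so at most $\theta N$ of its terms exceed $\theta/2$.

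\emph{Wrongly included vertices.} Let $B$ contain each $v$ that has a query $q=(z,v,T)$ with $z$ true and $|\hat S_q\setminus S|>\theta|T|/2$. Choose one such query for each $v\in B$. The sets $\hat S_q\setminus S$ have size at least $\theta D/2$. The greedy hitting set algorithm therefore gives a set $W\subseteq[n]\setminus S$ that meets all of them, with $|W|\lesssim n/(\theta D)$.

For each update, record the vectors $y_z$ for true $z$ and $x_w$ for $w\in W$, accurately enough to give their inner products within $\theta^2/12$. This takes $\lesssim\theta^{-4}$ bits per vector. Let $A$ be the set of vertices $v$ for which there are a true $z$ with $v\in Q_z$, and a $w\in W\cap N_F(v)$, whose recorded inner product is at least $\theta^2/8$ in some update. By construction, $B\subseteq A$.

The set $A$ is determined by $H$, $W$, the descriptions of the true blocks, and the records. So it is $b$-describable with $b\lesssim|H|+\theta^{-7}(|\Z|+n/D)$.

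Suppose that $v\in A\cap S$, with witnesses $z$ and $w$. Then $v\in I_z$, since $z$ is true. Since $w\notin S$, \eqref{eq:unaffected} shows that $vw$ is an edge of $G$. The constraint in \eqref{eq:sdp} then gives $\langle y_z,x_w\rangle=0$ in every update, a contradiction. Thus $A\cap S$ is empty, and Proposition~\ref{pr:balance} gives $|B|\le|A|\le C(b+\log n)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:init}}

\paragraph{Preliminaries}
Assumption~\ref{as:deg} holds throughout this subsection. Separating the vertices $u$ of degree below $D$ from the others gives
\begin{equation}\label{eq:spread}
\sum_v\max_u\mu(u,v)\le\frac2K,\qquad\max_v\pi(v)\le\frac2K,\qquad\frac1n\sum_a\max_bp_t(a,b)\le\frac2K.
\end{equation}
For $t=2$ the third bound follows from the first. It extends to larger $t$ because $p_{t-2}$ is doubly stochastic. We also note that $\|f_a\|_2\le1$ and $\|f^G_a\|_2\le1$.

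Let $\nu_j^*(x_0,\ldots,x_j)=\nu_j(x_0,\ldots,x_j)\,\Omega(s_{x_0},\ldots,s_{x_j})$, and let
\[\lambda^*(v,b,a,a')=\lambda(v,b,a,a')\,\Omega(s_a,s_v,s_{a'})\,g(s_a,s_b)^rg(s_{a'},s_b)^r.\]
Let $Z_j$ be the mean of $\sum_bp_j(x,b)^{1+\alpha}$, where $x$ is uniform for even $j$ and has law $\pi$ for odd $j$. Each row of $p_{j+1}$ is an average of rows of $p_j$. By Jensen's inequality, $Z_j$ is therefore nonincreasing, and it lies in $[n^{-\alpha},1]$. Hence some $t\in\mathcal T$ satisfies
\begin{equation}\label{eq:stall}
Z_{t/2}\le n^\gamma Z_{2t}.
\end{equation}
We fix this $t$.

Lemmas~\ref{le:path}--\ref{le:lambda} compare the computable quantities with their idealized versions. Lemma~\ref{le:ica} analyzes step 3 of Section~\ref{sec:init}. They are proved after the theorem.

\begin{lemma}\label{le:path}
For even $j\le t$, $\E\|\nu^G_j-\nu^*_j\|_1\le CK^{-1/2}$.
\end{lemma}

\begin{lemma}\label{le:kernel}
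Let $f^*_a(b)=g(s_a,s_b)^rf_a(b)$. Then
\[\E\,\frac1n\sum_a\|f^G_a-f_a^*\|_2^2\le Cn^\gamma K^{-\alpha/4}Z_t.\]
\end{lemma}

\begin{lemma}\label{le:lambda}
We have $|\lambda|\ge n^{-2\alpha}$ and $\E\|\lambda^G-\lambda^*\|_1\le C\delta|\lambda|$. Moreover,
\[\E\sum_{o,a,a'}\lambda(o,a,a')\left|\frac{\Gamma^G(a,a')}{\Gamma(a,a')}-\Psi(s_a,s_{a'})\right|\le C\delta|\lambda|.\]
\end{lemma}

\begin{lemma}\label{le:ica}
Let $L^0$ be a fixed symmetric $m\times m$ matrix with entries $O(\log n)$. Let $\sigma$ have independent Bernoulli$(c')$ entries. Suppose that $L$ is symmetric, has zero diagonal, and is independent of $w$. Suppose also that w.h.p.
\[|L_{ij}-L^0_{ij}-\log\Psi(\sigma_i,\sigma_j)|\le1/m\qquad\text{for all }i\ne j.\]
Then w.h.p. the list in step 3 has size $\lesssim1$ and contains $\sigma$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:init}]
We first draw the anchor $o=(v,b)$ from $\lambda/|\lambda|$, independently of $S$. By \eqref{eq:spread} and Jensen's inequality, the events $\{a=a'\}$ and $\{v=b\}$ have $\lambda$-mass at most $2/K$. So does each single value of $v$ or of $b$. Also $2/K\le\delta|\lambda|$.

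Call $o$ \emph{suitable} if $(s_v,s_b)=(0,\tau_*)$. Two independent anchors share a vertex with probability $O(\delta)$. By Chebyshev's inequality, w.h.p. the suitable anchors carry a constant fraction of $|\lambda|$.

Let $\rho^*_o(a)=\rho_o(a)\phi(s_a)$. For suitable $o$ we have $\lambda^*(o,a,a')=c_1\lambda(o)\rho_o^*(a)\rho_o^*(a')$, where $c_1>0$ is a constant. We also have $\E\|\rho_o\|_2^2\le\delta$, and hence $\E\big|\|\rho^*_o\|_1-1\big|\le C\delta^{1/2}$. We now apply Markov's inequality to these bounds and to Lemma~\ref{le:lambda}. With probability $1-o(1)$ over $(S,o)$, either $o$ is unsuitable or all of the following hold:
\begin{enumerate}
\item[(a)] $\lambda^G(o)\ge c_1\lambda(o)/2$, and $\|\rho^G_o-\rho_o^*\|_1\le C\delta^{1/3}$.
\item[(b)] $\|\rho_o\|_2^2\le\delta^{2/3}$.
\item[(c)] For $a,a'$ drawn independently from $\rho_o$, the ratio $\Gamma^G(a,a')/\Gamma(a,a')$ is within $\delta^{1/3}$ of $\Psi(s_a,s_{a'})$, except with probability $\delta^{1/3}$.
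\end{enumerate}
To get (a), sum the difference $\lambda^G(o,a,a')-\lambda^*(o,a,a')$ first over both $a$ and $a'$, and then over $a'$ alone.

Consider the idealized sampler that accepts when $U_j\le\rho_o^*(a_j)$ and retains when $U_j\le\rho_o(a_j)\min\phi$. The actual sampler reads $mn\max\phi$ pairs on average. By (a) and Wald's identity, except with probability $Cm\delta^{1/3}=o(1)$, the two samplers accept the same vertices, and they also retain the same vertices if $\hat s$ is correct. The idealized retained set is determined by $t$, $o$, the stream, and the number of pairs read. W.h.p. these take $O(\log n)$ bits.

The vertices with $U_j\le\rho_o(a_j)\max\phi$ are independent draws from $\rho_o$. Each is accepted by the idealized sampler with probability $\phi(s_{a_j})/\max\phi$, so w.h.p. the first $Cm$ of them suffice. By (b), w.h.p. these are distinct from each other and from $v$ and $b$, so their bits can be revealed one at a time. Thus, up to total variation $o(1)$, the accepted vertices are independent draws from $\rho_o$, and their bits are independent Bernoulli$(c')$ variables that are independent of the vertices. Each is retained with probability $\min\phi$, so w.h.p. at least $k_0$ are retained.

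By (c) and $m^2\delta^{1/3}=o(1)$, Lemma~\ref{le:ica} applies with $L^0=\log\Gamma$. These entries are $O(\log n)$, because all accepted vertices have $f_a(b)>0$ and nonzero transition probabilities are at least $n^{-2}$.

By one more use of Markov's inequality, w.h.p. over $S$ a constant fraction of $|\lambda|$ lies on anchors that satisfy (a) and that give a true block of size at least $k_0$ with probability $\gtrsim1$. By (a) and Lemma~\ref{le:lambda}, w.h.p. $|\lambda^G|$ is within a constant factor of $|\lambda|$. So each block drawn by the algorithm is true, with size at least $k_0$, with probability $\gtrsim1$. Given $S$, the blocks are independent.

Finally, an accepted vertex takes any given value with probability at most $1/(n|\lambda^G|)\le Cn^{2\alpha-1}$. A block therefore meets some other block with probability at most $Cm^2n^{-2\alpha}\le n^{-\alpha}$. Declare a cluster sound if its block is true, has size at least $k_0$, and meets no other block. Then V1--V3 hold w.h.p. with $H=\emptyset$.
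\end{proof}

\paragraph{Proof of Lemmas \ref{le:path}--\ref{le:ica}}

\begin{proof}[Proof of Lemma~\ref{le:path}]
Let $\mu^*(u,v)=\mu(u,v)\omega(s_u,s_v)$. Suppose that $u$ has $F$-degree at least $D$. If $u\notin S$, then row $u$ of $\mu^G$ equals row $u$ of $\mu^*$. If $u\in S$, then the $\ell_1$ distance between the rows is
\[\frac1n\left|1-\frac{\deg_G(u)}{(1-c)\deg_F(u)}\right|,\]
which has mean at most $C/(nK)$. The other rows contribute at most $C/K$ in total. So $\E\|\mu^G-\mu^*\|_1\le C/K$.

Let $\pi^*(v)=\pi(v)h(s_v)$. By a variance bound, Cauchy--Schwarz and \eqref{eq:spread},
\begin{align*}
\E\sum_v\Big|\sum_u\mu^*(u,v)-\pi^*(v)\Big|&\le C\sum_v\Big(\sum_u\mu(u,v)^2\Big)^{1/2}\\
&\le C\Big(\sum_v\max_u\mu(u,v)\Big)^{1/2}\le CK^{-1/2}.
\end{align*}
Hence $\E\|\pi^G-\pi^*\|_1\le CK^{-1/2}$.

The measure $\nu_j^*$ is generated by the forward kernel $n\mu^*$ and the backward kernel $\mu^*/\pi^*$. After each step it is at most $C$ times the corresponding measure for $F$. We replace these kernels by those of $G$ one at a time, starting from the last. A forward step costs at most $C\|\mu^G-\mu^*\|_1$ in $\ell_1$ distance. A backward step costs at most
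\[C\sum_{u,v}\left|\pi^*(v)\frac{\mu^G(u,v)}{\pi^G(v)}-\mu^*(u,v)\right|\le C\big(\|\pi^G-\pi^*\|_1+\|\mu^G-\mu^*\|_1\big),\]
where the backward kernel of $G$ is any distribution if $\pi^G(v)=0$. Summing over the steps proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:kernel}]
Write $p=p_t$. Since $(x^r-y^r)^2\le|x^{1+\alpha}-y^{1+\alpha}|$, it suffices to bound the mean of $\frac1n\sum_{a,b}|(p^G)^{1+\alpha}-(gp)^{1+\alpha}|$.

Let $p^*(a,b)$ be $n$ times the $\nu^*_t$-mass of the paths from $a$ to $b$, so that $p^*\le Cp$. By Lemma~\ref{le:path}, replacing $p^G$ by $p^*$ costs at most $CK^{-1/2}$. What remains is at most a constant times
\begin{equation}\label{eq:tilt}
\frac1n\sum_{a,b}p(a,b)^\alpha\ \E\big|p^*(a,b)-g(s_a,s_b)p(a,b)\big|.
\end{equation}
Call a path $(x_0,\ldots,x_t)$ \emph{irregular} if any of the following holds:
\begin{enumerate}
\item Some step has probability above $K^{-1/2}$, in either direction.
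\item Some vertex is repeated.
\item For the path or its reversal, $p_{t-j}(x_j,x_t)>K^{1/4}p(x_0,x_t)$ for some $1\le j\le t/2$.
\end{enumerate}
The first event has $\nu_t$-probability at most $CK^{-1/2}$, by Assumption~\ref{as:deg}, \eqref{eq:spread} and Markov's inequality. The probability of the second event without the first is at most $t^2K^{-1/2}$. On the third event, $p(x_0,x_t)^\alpha\le K^{-\alpha/4}p_{t-j}(x_j,x_t)^\alpha$, and the last factor has mean $Z_{t-j}\le Z_{t/2}$. By \eqref{eq:stall}, irregular paths contribute at most $C(K^{-1/2}+n^\gamma K^{-\alpha/4}Z_t)$ to \eqref{eq:tilt}.

Now fix $a$ and $b$, and weight each path between them by $n\nu_t$. For $1\le j\le t/2$, the regular paths with $x_j=u$ have total weight at most $K^{-1/2}p_{t-j}(u,b)$. If any such path exists, this is at most $K^{-1/4}p(a,b)$. By reversal, the same bound holds for $t/2<j<t$.

Given $s_a$ and $s_b$, the factor $\Omega$ of a regular path has mean $g(s_a,s_b)$. The factors of two such paths are independent unless the paths share an internal vertex. So the weighted sum over regular paths has conditional variance at most $CK^{-1/4}p(a,b)^2$, and these paths contribute at most $CK^{-1/8}Z_t$ to \eqref{eq:tilt}. Since $Z_t\ge n^{-\alpha}$, each of the error terms is at most $Cn^\gamma K^{-\alpha/4}Z_t$.
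\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:lambda}]
Fix $(v,b)$, let $a$ be one backward step from $v$, and let $P=p_t(a,b)$. H\"older's inequality gives
\[(\E P)^{1+\alpha}\le\big((\E P^r)^2\big)^{\alpha}\big(\E P^{1+\alpha}\big)^{1-\alpha}.\]
Summing over $(v,b)$ with weights $\pi(v)$, and using H\"older's inequality again, gives $Z_{t+1}\le|\lambda|^\alpha Z_t^{1-\alpha}$. By \eqref{eq:stall},
\[|\lambda|\ge n^{-\gamma/\alpha}Z_t\ge n^{-2\alpha}.\]

Under $\nu_2$, both $a$ and $a'$ are uniform, and the mean of $\|f_a\|_2^2$ is $Z_t$. Cauchy--Schwarz and Lemma~\ref{le:kernel} give
\begin{equation}\label{eq:ff}
\begin{aligned}
&\E\sum_{a,v,a'}\nu_2(a,v,a')\sum_b\big|f^G_a(b)f^G_{a'}(b)-f^*_a(b)f^*_{a'}(b)\big|\\
&\qquad\le Cn^{\gamma/2}K^{-\alpha/8}Z_t\le C\delta|\lambda|.
\end{aligned}
\end{equation}
The bound on $\lambda^G-\lambda^*$ follows from \eqref{eq:ff} and Lemma~\ref{le:path}, because $\nu^*_2\le C\nu_2$, $\Gamma^G\le1$ and $K^{-1/2}\le\delta|\lambda|$.

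For the last claim, averaging over the bits $s_b$ gives
\begin{align*}
\E\big|\langle f^*_a,f^*_{a'}\rangle-\Gamma(a,a')\Psi(s_a,s_{a'})\big|&\le C\Big(\sum_bf_a(b)^2f_{a'}(b)^2\Big)^{1/2}\\
&\le C\max_bp_t(a,b)^{1/2}.
\end{align*}
This bound also covers the terms $b\in\{a,a'\}$. By \eqref{eq:spread}, its mean under $\nu_2$ is at most $CK^{-1/2}$. Combining this with \eqref{eq:ff} and $\sum_b\lambda(v,b,a,a')=\nu_2(a,v,a')\Gamma(a,a')$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:ica}]
All bounds in this proof hold w.h.p. Let $\xi=\Pi\sigma/\|\Pi\sigma\|_2$. Its entries have modulus of order $m^{-1/2}$, and are positive exactly where $\sigma_i=1$. By Hoeffding's inequality, for any $m^{O(1)}$ vectors $u$ that are independent of $\sigma$,
\begin{equation}\label{eq:hoeff}
|\langle u,\xi\rangle|\lesssim m^{-1/2}\|u\|_2.
\end{equation}

Since $\Psi$ is positive definite, $\log\Psi(\sigma_i,\sigma_j)$ is a positive multiple of $\sigma_i\sigma_j$, plus terms that centering removes. Hence
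\[M=A+\beta\xi\xi^T+E,\qquad A=\Pi L^0\Pi/m,\]
where $\beta>0$ is of constant order. The entries of $A$ are $\lesssim1/m$, $A\mathbf 1=0$, and the rows of $E$ have norm $\lesssim1/m$. By \eqref{eq:hoeff}, the entries of $A\xi$ and of $M\xi-\beta\xi$ are $\lesssim1/m$. Below, $\approx$ denotes an error $\lesssim m^{-1/2}$ in Euclidean or operator norm.

Let $\Xi=\sqrt m\diag(\xi)$. By \eqref{eq:hoeff}, the entries of $A\Xi A$ are $\lesssim m^{-3/2}$, so $A\Xi A\approx0$. The vector $\Xi\xi$ is a bounded linear combination of $\xi$ and $\mathbf 1/\sqrt m$, so $A\Xi\xi\approx0$. Therefore
\[Y(\xi)\approx\beta M\Xi M\approx\chi\,\xi\xi^T,\qquad\chi=\beta^3\,\xi^T\Xi\xi.\]
Here $\xi^T\Xi\xi$ is the sample skewness of $\sigma$. As $c'\ne1/2$, $|\chi|$ is of constant order.

Write $w=w'+w_0\xi$ with $w'\perp\xi$. Given $(L,\sigma,w')$, the variable $w_0$ is standard Gaussian. Let $y=\sqrt m\,Aw$. This vector is independent of $\sigma$, sums to zero, and has entries $\lesssim1$. The entries of $\sqrt m\,Mw'-y$ are $\lesssim m^{-1/2}$. By \eqref{eq:hoeff}, $A\diag(y)\xi\approx0$ and $\xi^T\diag(y)\xi=m^{-1/2}\langle y,\Xi\xi\rangle\approx0$. It follows that $Y(w')\xi\approx0$. Letting $Y_0$ be the compression of $Y(w')$ to $\xi^\perp$, we obtain
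\[Y(w)\approx Y_0+w_0\chi\,\xi\xi^T.\]

Both $Y_0$ and $Y(w)$ have Frobenius norm $\lesssim1$, so each has $\lesssim1$ eigenvalues of modulus at least $1/\log m$. This bounds the size of the list. Since $Y_0$ and $\chi$ do not depend on $w_0$, w.h.p. $w_0\chi$ has modulus at least $2/\log m$ and is at distance at least $m^{-1/4}$ from the spectrum of $Y_0$.

By Weyl's inequality, $Y(w)$ then has a simple eigenvalue $\approx w_0\chi$. Let $x$ be its unit eigenvector. Projecting the eigenvalue equation onto $\xi^\perp$ shows that $\|x-\xi\|_2\lesssim m^{-1/4}$, for one choice of sign. The rows of $M$ have norm $\lesssim m^{-1/2}$, so the entries of $Mx-\beta\xi$ are $\lesssim m^{-3/4}$. Hence $1\{Mx>0\}=\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{th:step}}

\paragraph{Preliminaries}
Lemma~\ref{le:sparse} records two properties of the sampled graphs.

\begin{lemma}\label{le:sparse}
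W.h.p. both of the following hold:
\begin{enumerate}
\item For all $A,H\subseteq[n]$ such that each vertex of $A$ has at most $D$ $F$-neighbors outside $H$, at most $C(|A|+|H|)\log n$ edges of $F^\circ$ join $A$ to $[n]\setminus H$.
\item Every independent set of $G^\circ$ spans at most $nD$ edges of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:step}]
We argue on the events of Proposition~\ref{pr:balance} and Lemma~\ref{le:sparse}. Every other probability bound below is over fresh random choices, given $S$ and the earlier history, and does not condition on those two events. By V1, a description of $H$, of the good blocks and of their groups takes $\lesssim|H|+|\Z|\lesssim X/\zeta$ bits.

\emph{Step 1: the good blocks process many vertices.}
Let $(P_z)$ be the lexicographically first family of disjoint subsets as in V3. Its union has size $\gtrsim X$ and is determined by the description above. By Proposition~\ref{pr:balance}, $\gtrsim X$ of its vertices lie in $S$, and hence in the corresponding sets $I_z$.

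At most $X/L_1$ vertices are ever processed $L_1$ times. When a cluster is assigned, the chance that a given vertex is marked in its group is the fraction of groups in which that vertex is currently marked. At most $X\kappa_*$ marks are made in total, and the $P_z$ are disjoint. So the expected number of their vertices that are skipped because of a mark is at most $X\kappa_*/K=X/\zeta$.

Each good block processes at least as many vertices as there are vertices in $P_z\cap S$ that escape both reasons for skipping. For large enough $L_1$, w.h.p. the good blocks therefore process $\gtrsim X$ vertices. As each vertex is processed at most $L_1$ times, the good blocks produce either $\gtrsim X$ distinct kept vertices or $\gtrsim X$ distinct full vertices.

\emph{Step 2: many kept vertices give the first conclusion.}
Every edge of $G^\circ$ has an endpoint outside $S$, and such a vertex can be kept only by a block that is not true. By V2, the matchings delete $\lesssim k|\Z|/\zeta=X/\zeta$ vertices from the sound clusters. So $\gtrsim X$ distinct vertices remain, and some group returns $\gtrsim X/K$ of them. From now on we suppose instead that there are $\gtrsim X$ full vertices.

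\emph{Step 3: transfer from treated to untreated vertices.}
Call a set $U$ \emph{expanding} if its vertices can be attached to good blocks that contain them, with at most $k$ per block, and can each be given $\kappa_*$ of their $F^\circ$-neighbors, so that these neighbor sets are disjoint within each group. The full vertices of the good blocks form an expanding set.

This definition refers only to $F^\circ$ and the description above. So the lexicographically first expanding set of maximum size is describable by $\lesssim X/\zeta$ bits. Subsets of expanding sets are expanding. By Proposition~\ref{pr:balance}, there is thus an expanding set $U$ with $U\cap S=\emptyset$ and $|U|\gtrsim X$. The factor hidden here does not depend on $L_2$.

\emph{Step 4: the good blocks make many selections.}
Let $\Z_\ell$ be the set of blocks in group $\ell$, and let $H_\ell^i$ be the value of $H_\ell$ after stage $i$. A selection in stage $i$ adds at most $2\kappa_i$ vertices, so
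\begin{equation}\label{eq:Hsize}
|H^i_\ell|\le4\kappa_ik|\Z_\ell|.
\end{equation}
Let $A_\ell$ contain the vertices of $U$ in group $\ell$ that have fewer than $D$ $F$-neighbors outside $H^R_\ell$. Counting their disjoint neighbor sets, Lemma~\ref{le:sparse} gives $\kappa_*|A_\ell|\lesssim|A_\ell|+|H_\ell^R|$. Hence
\[\sum_\ell|A_\ell|\lesssim X\kappa_R/\kappa_*=X/\zeta.\]
Also, at most $RX/L_2$ vertices are selected $L_2$ times. For large enough $L_2$, at least half of $U$ is of neither kind.

Let $v$ be such a vertex, attached to block $z$ in group $\ell$. Then $v\in Q_z\setminus I_z$, and $N_G(v)=N_F(v)$ by \eqref{eq:unaffected}. The numbers $d_i=|N_G(v)\setminus H^i_\ell|$ lie in $[D,n]$. Since $\Lambda^R\ge n$, there is a stage $i$ with $d_i\ge d_{i-1}/\Lambda$. The query of $z$ and $v$ meets the second and third conditions for selection throughout that stage. So either it is selected, or $z$ makes $k$ selections.

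At most $k$ vertices of $U$ are attached to each block, so the good blocks make at least $|U|/2$ selections in all. We fix a stage $i$ in which they make $\gtrsim X$ selections, and write $b=\lceil\kappa_i/k'\rceil$.

\emph{Step 5: nearly all new blocks in sound clusters are true.}
We apply Proposition~\ref{pr:extend} to stage $i$. There are at most $4\Lambda X$ queries, so $\theta N\le X/\zeta$. We have $\theta^{-1}\le(k')^3=k^{1/10}$, $k\le n^\epsilon$ and $X\ge n^{1-\epsilon}$. Therefore
\[|B|\lesssim X/\zeta+k^{0.7}\big(X/k+n^{1-2\epsilon}\big)\lesssim X/\zeta.\]
Call a selected query \emph{reliable} if its block is true and $|\hat S_q\triangle(T\cap S)|\le\theta|T|$. By V2 and the cap $L_2$, only $\lesssim X/\zeta$ of the selections from sound clusters are unreliable.

A reliable query has $v\notin S$, so $T=N_F(v)\setminus H_\ell^{i-1}$ by \eqref{eq:unaffected}. Each set $Q$ that it creates is therefore determined by $H_\ell^{i-1}$, $v$ and the index of a stream. Since $Q$ is drawn after $\hat S_q$ is fixed, we have $I=Q\cap S$ except with probability $4\Lambda k'\theta=4/\Lambda$. We take $H_\ell^{i-1}$ as the reference set for group $\ell$. By Markov's inequality, w.h.p. the sound clusters gain $\gtrsim Xb$ true blocks and $\lesssim Xb/\zeta$ other blocks in stage $i$.

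A selection adds at most $2\kappa_i\le D/2$ vertices to $H_\ell$. So until a new block has found $k'$ distinct vertices outside $H_\ell$, each of its draws finds another with probability at least $1/(2\Lambda)$. By a Chernoff bound and a union bound, w.h.p. every new block adds $k'$ vertices to $H_\ell$. These sets are disjoint within a group, which gives V3 for every child system.

\emph{Step 6: choice of a group.}
Let $\mathcal C_\ell$ be the number of clusters in group $\ell$. Let $N_\ell$ and $E_\ell$ be the numbers of true and other blocks created in its sound clusters during stage $i$. Let
\[V_\ell=\frac{Xb}K+kb|\Z_\ell|+\zeta E_\ell+\frac{Xb\,\mathcal C_\ell}{\mathcal C}.\]
We have $\sum_\ell N_\ell\gtrsim Xb\gtrsim\sum_\ell V_\ell$, so some group satisfies $N_\ell\gtrsim V_\ell$.

Its child system $\Z'$ at stage $i$ has $N_\ell\le|\Z'|\le kb|\Z_\ell|$. The second and third terms of $V_\ell$ give V2. The second also gives $X'\gtrsim\kappa_ik|\Z_\ell|$, which with \eqref{eq:Hsize} gives $|H^{i-1}_\ell|\lesssim X'/\zeta$. This is V1. The first and fourth terms give $X'\gtrsim X\kappa_i/K$ and $X'/\mathcal C'\gtrsim\kappa_iX/\mathcal C$. Since $\kappa_i=n^{\epsilon-o(1)}$, the second conclusion of the theorem follows.
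\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:sparse}]
For fixed $H$ and nonempty $A$, the number $W$ of edges in the first claim is binomial with mean at most $|A|$. So $\E e^W\le e^{2|A|}$, and
\[P\big(W\ge2|A|+2(|A|+|H|)\log n\big)\le n^{-2(|A|+|H|)}.\]
The sum of these bounds over $A$ and $H$ is $o(1)$. For the second claim, a set that spans more than $nD$ edges of $G$ is independent in $G^\circ$ with probability at most $e^{-n}$, and there are $2^n$ sets.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

\begin{proof}
First suppose that the bits $s_v$ are independent. If Assumption~\ref{as:deg} fails, then at least $n/K$ vertices have $G$-degree below $D$. The greedy algorithm finds an independent set of size $\Omega(n^{1-3\epsilon})$ among them.

Otherwise, Theorem~\ref{th:init} gives a valid system with $X\ge n^{1-\epsilon/5}$. We apply Theorem~\ref{th:step} repeatedly, passing to a valid child whenever its first conclusion fails. There are at most $J$ applications, so $X\ge n^{1-\epsilon}$ throughout. If the first conclusion failed every time, we would reach a valid system with $X/\mathcal C\ge n^{J\epsilon-o(1)}\ge n^{2-o(1)}$. This is impossible, because V2 and V3 imply $X\lesssim n$.

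So w.h.p. some stopping step returns an independent set $W$ of $G^\circ$ with $|W|\ge n^{1-2\epsilon-o(1)}$. By Lemma~\ref{le:sparse}, $W$ spans at most $nD$ edges of $G$. The minimum-degree greedy algorithm attains Tur\'an's bound, so it finds an independent set of $G$ of size at least
\[\frac{|W|^2}{2nD+|W|}\ge n^{1-7\epsilon}.\]

Now let $S$ be a uniformly random set of size $\lfloor cn\rfloor$. We run the algorithm on the first $n'=\lfloor n/\log n\rfloor$ vertices. For an urn of $n$ balls in two colors, $n'$ draws with and without replacement differ in total variation by at most $4n'/n$ \citep{dfr}. So the bits of these vertices are within total variation $o(1)$ of independent Bernoulli$(c)$ bits. W.h.p. we obtain an independent set of $G$, which is a clique of the input graph, of size at least $(n')^{1-7\epsilon}\ge n^{1-8\epsilon}$. Running the algorithm with $\min(\epsilon/8,1/20)$ in place of $\epsilon$ completes the proof.
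\end{proof}

\end{document}
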